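\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\T}{\mathbf{T}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
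\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Conjugation, asphericity, and separability]
{Galois conjugation, asphericity, and subgroup separability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conjugation by an automorphism of $\C$ preserves the finite covers of a
projective variety, and indeed its profinite homotopy type. We show that it
does not preserve asphericity: there is a smooth projective surface with a
locally $\CAT(-1)$ metric, one of whose conjugates has torsion in its
fundamental group. The source of this example is a triangle of totally
geodesic curves on a ball quotient which closes up in every finite cover,
but not in the universal cover. The same triangles disprove quasiconvex
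subgroup separability for a large class of lattices of rank one. Every
cocompact arithmetic lattice of simplest type in $\PU(n,1)$, and every
cocompact lattice in $\Sp(n,1)$ or $F_{4(-20)}$, where $n\ge 2$, has a
quasiconvex subgroup of infinite index that maps onto all of its finite
quotients.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sect:intro}

\subsection{Conjugate varieties}
\label{subsec:conj-intro}

Let $X$ be a smooth complex projective variety, and let $X^\sigma$ be its
conjugate by $\sigma\in\Aut(\C)$. The two varieties have the same finite
covers, so their fundamental groups have isomorphic profinite completions;
they even have the same profinite homotopy type \cite{AM}. Serre
\cite{Serre} discovered that the groups themselves may differ. Since then,
a basic problem has been to decide which topological properties can be
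read from the algebraic variety, and which depend on the embedding of its
field of definition into $\C$.

There has been recent progress on both sides. Hughes, Llosa Isenrich, Py,
Stover, and Vidussi \cite{HLPSV} recover from the algebraic fundamental
group the fibrations over hyperbolic orbifold curves and the
Bieri--Neumann--Strebel invariant. Suciu \cite{Suciu} recovers the
degree-one cohomology jump loci, up to isogeny, and the lower central
series quotients of all verbal quotients. On the other hand, Hu and Wu
\cite{HuWu} have constructed surfaces with infinite fundamental group and
no nontrivial finite covers.

Asphericity is a standing hypothesis in much of this subject; see
\cite{Catanese} for a survey. The opening question of \cite{HLPSV} concerns
aspherical varieties, and the jump loci in higher degrees are compared in
\cite{Suciu} for two aspherical varieties whose groups are good in the
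sense of Serre. In the classical families, the hypothesis passes to
conjugates. This is clear for abelian varieties, products of curves,
Kodaira fibrations, and their free quotients; it follows from Yau's theorem
\cite{Yau} for compact ball quotients, and it is a theorem of Kazhdan
\cite{Kazhdan} for arithmetic varieties. In the examples of
\cite{MilneSuh, BCG, Stover}, conjugation changes the fundamental group,
but the universal cover stays contractible. We show that in general it
does not (Theorem~\ref{thm:aspherical}).

\subsection{Separability}
\label{subsec:sep-intro}

The reason has to do with the profinite topology on a lattice, and it is of
independent interest. A subset of a group is \emph{separable} if it is
closed in that topology. Quasiconvex subgroups are separable in surface
groups \cite{Scott}, in the groups of closed hyperbolic $3$-manifolds
\cite{Agol}, and in cocompact arithmetic lattices of simplest type in
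$\operatorname{SO}(n,1)$ \cite{BHW}. By a theorem of Agol, Groves, and
Manning \cite{AGM}, they would be separable in every hyperbolic group if
all hyperbolic groups were residually finite. A hyperbolic group that is
not residually finite has recently been found \cite{OpenAI}, but this
leaves the question open for any given lattice acting on a complex,
quaternionic, or octonionic hyperbolic space.

Let $F\subset\R$ be a totally real number field, $E\subset\C$ a totally
imaginary quadratic extension of $F$, and $h$ a hermitian form on
$E^{n+1}$. Suppose that $h$ has signature $(n,1)$ at the given real place
of $F$ and is definite at the others. The lattices in $\PU(n,1)$
commensurable with the image of $\SU(h,\OO_E)$ are said to be of
\emph{simplest type}. For $n\ge2$, they are cocompact precisely when
$F\ne\Q$.

\subsection{Results}
\label{subsec:results}

\begin{theoremalph}
\label{thm:aspherical}
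There are a smooth complex projective surface $X$ and an automorphism
$\tau$ of $\C$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}, itemsep=2pt]
\item \label{A-cat}
$X$ carries a locally $\CAT(-1)$ metric. In particular, $X$ is aspherical,
and $\pi_1(X)$ is torsion-free and hyperbolic.
\item \label{A-torsion}
$\pi_1(X^\tau)$ retracts onto a subgroup of order $2$. In particular,
$X^\tau$ is not aspherical.
\end{enumerate}
Consequently, the profinite completion of $\pi_1(X)$ contains an
involution, and $\pi_1(X)$ is not good.
\end{theoremalph}

Taking products with curves of positive genus, we see that in every
dimension at least two, asphericity is not determined by the profinite
homotopy type of a smooth projective variety, nor by the variety itself as
an abstract scheme. We know of no earlier example of this kind.

\begin{theoremalph}
\label{thm:separability}
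Let $n\ge2$, and let $\Gamma$ be a cocompact lattice of simplest type in
$\PU(n,1)$, or any cocompact lattice in $\Sp(n,1)$ or $F_{4(-20)}$.
\begin{enumerate}[label=\textup{(\roman*)}, itemsep=2pt]
\item \label{B-product}
There are three quasiconvex closed surface subgroups
$H_1,H_2,H_3\le\Gamma$ whose product $H_1H_2H_3$ is not separable.
\item \label{B-subgroup}
$\Gamma$ has a quasiconvex subgroup that is not separable.
\item \label{B-dense}
$\Gamma$ has a quasiconvex subgroup of infinite index that maps onto every
finite quotient of $\Gamma$.
\end{enumerate}
\end{theoremalph}

Thus the theorem of Bergeron, Haglund, and Wise \cite{BHW} fails for the
corresponding lattices in each of the other families of rank one. The new
input is part~\ref{B-product}; the other two parts follow from it by
theorems of Minasyan \cite{Minasyan-sep, Minasyan-res}. For $\Sp(n,1)$ and
$F_{4(-20)}$, part~\ref{B-subgroup} would be a consequence of the
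congruence subgroup property (compare \cite{Lubotzky}), which we neither
assume nor prove. For lattices of simplest type in $\PU(n,1)$, that
property is false \cite{Kazhdan-Weil}. Together with \cite{AGM},
part~\ref{B-subgroup} also gives a short proof, independent of
\cite{OpenAI}, that some hyperbolic group is not residually finite.

\subsection{Triangles}
\label{subsec:method}

Both theorems come from one observation. The complex hyperbolic plane
contains a triangle of complex geodesics with angles $\pi/2$, $\pi/3$, and
$\pi/7$. Suppose that it projects to three compact curves on a ball
quotient. The conjugate curves under $e^{2\pi i/7}\mapsto e^{4\pi i/7}$
are again totally geodesic, and they meet at angles $\pi/2$, $\pi/3$, and
$2\pi/7$. These angles are too large for a triangle in the ball, so the
conjugate curves do not lift to a triangle in the universal cover. Yet they
lift to a triangle in every finite cover, because that is an algebraic
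condition. This is a failure of separability. Moreover, a triangle in the
branch locus creates torsion in the fundamental group of a suitable
branched cover, and in the conjugate cover there is no triangle to do so.

The idea of comparing the full profinite completions of lattices in
$\PU(n,1)$ through conjugation is that of Milne and Suh \cite{MilneSuh} and
Stover \cite{Stover}. A Gram matrix that is represented at all finite
places, but has the wrong signatures, is familiar from Kudla's incoherent
spaces \cite{Kudla}. Branched covers along totally geodesic submanifolds
were introduced into negative curvature by Mostow and Siu \cite{MostowSiu}
and by Gromov and Thurston \cite{GT}; for their existence we rely on Stover
and Toledo \cite{ST}.

\subsection{Organization}
\label{subsec:organization}

Section~\ref{sect:triangles} determines how triangles of curves and their
angles behave under conjugation. Section~\ref{sect:separability} proves
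Theorem~\ref{thm:separability}. Section~\ref{sect:bending}, which is
independent of the previous two, puts negatively curved metrics on covers
branched along curves with widely spaced crossings.
Section~\ref{sect:covers} constructs the surface of
Theorem~\ref{thm:aspherical}.

\section{From triangles of curves to products of subgroups}
\label{sect:triangles}

\subsection{Closing a triangle}
\label{subsec:closing}

Let $X$ be a smooth connected complex projective variety.

\begin{definition}
\label{def:triangle}
A \emph{triangle} $\T$ on $X$ consists of morphisms $f_i\colon C_i\to X$
from smooth connected projective curves, indexed by $i\in\Z/3$, and of
points $a_i,b_i\in C_i$ with $f_i(b_i)=f_{i+1}(a_{i+1})$.
\end{definition}

Take $x=f_1(a_1)$ as basepoint. Let $P(\T)\subseteq\pi_1(X,x)$ be the set
of classes of the loops $f_1(\gamma_1)f_2(\gamma_2)f_3(\gamma_3)$, where
$\gamma_i$ is a path in $C_i$ from $a_i$ to $b_i$. Fix one such loop, with
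class $g$, and let $H_i$ be the image of $\pi_1(C_i,a_i)$, transported to
$x$ along the first $i-1$ sides of this loop. Then
\begin{equation}
\label{eq:product}
P(\T)=H_1H_2H_3\,g .
\end{equation}
We say that $\T$ \emph{closes} in a connected regular cover $Y\to X$ if
$P(\T)$ meets the subgroup $\pi_1(Y)$.

\begin{lemma}
\label{lem:closing}
Let $Y\to X$ be a finite connected regular cover, and let
$\sigma\in\Aut(\C)$. Then $\T$ closes in $Y$ if and only if $\T^\sigma$
closes in $Y^\sigma$.
\end{lemma}

\begin{proof}
By path lifting, $\T$ closes in $Y$ if and only if there are connected
components $C_i'$ of $C_i\times_XY$, and points $a_i',b_i'\in C_i'$ above
$a_i,b_i$, such that $b_i'$ and $a_{i+1}'$ have the same image in $Y$ for
each $i$. The connected components of a complex variety are the same in the
classical and the Zariski topologies, so this condition is preserved by
$\sigma$.
\end{proof}

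\begin{corollary}
\label{cor:nonseparable}
Suppose that $\T^\sigma$ closes in the universal cover of $X^\sigma$, but
that $\T$ does not close in the universal cover of $X$. Then $H_1H_2H_3$ is
not separable in $\pi_1(X)$.
\end{corollary}

\begin{proof}
The triangle $\T^\sigma$ closes in every regular cover of $X^\sigma$. Every
finite cover of $X$ is algebraic, by the Riemann existence theorem, so
Lemma~\ref{lem:closing} shows that $P(\T)$ meets every normal subgroup of
finite index in $\pi_1(X)$. Thus $1$ lies in the profinite closure of
$P(\T)$, but not in $P(\T)$. Now use \eqref{eq:product}.
\end{proof}

\subsection{Angles}
\label{subsec:angles}

Let $h$ be a hermitian form of signature $(2,1)$ on $\C^3$, and let $\B$ be
the complex hyperbolic plane, that is, the set of negative lines in $\C^3$.
We normalize its sectional curvatures to lie in $[-4,-1]$. A vector $e$
with $h(e,e)>0$ determines a complex geodesic $e^\perp\subset\B$, which we
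simply call a \emph{line}. If $e^\perp$ and $e'^\perp$ meet at an angle
$\theta$, we put
\begin{equation}
\label{eq:angle}
c(e^\perp,e'^\perp)=\cos^2\theta=\frac{|h(e,e')|^2}{h(e,e)\,h(e',e')} ,
\end{equation}
and call this number the \emph{invariant} of the crossing.

\begin{lemma}
\label{lem:gram}
If three lines in $\B$ meet pairwise, with invariants $0$, $c$, and $c'$,
then $c+c'\ge1$.
\end{lemma}

\begin{proof}
Choose unit vectors defining the lines, the first two being orthogonal.
The leading principal minors of their Gram matrix are $1$, $1$, and
$1-c-c'$. If $c+c'<1$, this matrix is positive definite, which is
impossible in signature $(2,1)$.
\end{proof}

A \emph{ball quotient} is a surface $X=\Gamma\backslash\B$, with $\Gamma$ a
torsion-free cocompact lattice in $\PU(2,1)$. A \emph{geodesic curve} on
$X$ is a totally geodesic holomorphic immersion $f\colon C\to X$ of a
compact connected curve. It lifts to a line in $\B$, and $f_*\pi_1(C)$ is a
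closed surface group acting cocompactly on this line, hence a quasiconvex
subgroup of $\Gamma$.

\begin{lemma}
\label{lem:angles}
Let $X$ be a ball quotient, and let $\sigma\in\Aut(\C)$.
\begin{enumerate}[label=\textup{(\roman*)}, itemsep=1.5pt]
\item \label{ang-ball}
$X^\sigma$ is a ball quotient, and the conjugate of a geodesic curve on $X$
is a geodesic curve on $X^\sigma$.
\item \label{ang-angle}
If two branches of geodesic curves on $X$ cross with invariant $c$, then
their conjugates cross with invariant $\sigma(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Yau}, ball quotients are the smooth projective surfaces with ample
canonical class and $c_1^2=3c_2$; these conditions are invariant under
$\sigma$. For an immersed curve $f\colon C\to X$ of genus $g$, the Gauss
equation and the Gauss--Bonnet formula give $\deg f^*K_X\le 3(g-1)$, with
equality if and only if the second fundamental form vanishes. The equality
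is invariant under $\sigma$, which proves \ref{ang-ball}.

Let $f\colon C\to X$ be a geodesic curve, with normal bundle $N$. The
orthogonal projection $\Pi_C\colon f^*T_X\to T_C$ is parallel, hence
holomorphic, hence algebraic. It is the only holomorphic projection onto
$T_C$. Indeed, $\deg T_C=2-2g$ and $\deg N=1-g$, with $g\ge2$, so that
$\Hom(N,T_C)=0$. By this uniqueness, $(\Pi_C)^\sigma=\Pi_{C^\sigma}$.
Finally, if branches of $C$ and $C'$ cross at $x$, their invariant is the
trace of the endomorphism $\Pi_C\Pi_{C'}$ of $T_xX$. This proves
\ref{ang-angle}.
\end{proof}

\subsection{Arithmetic ball quotients}
\label{subsec:arithmetic}

Let $F$, $E$, and $h$ be as in \S\ref{subsec:sep-intro}, with $n=2$ and
$F\ne\Q$. For $N\ge3$, the principal congruence subgroup
$\Gamma(N)\le\SU(h,\OO_E)$ is torsion-free, and we regard it as a subgroup
of $\PU(2,1)$. Put $X_N=\Gamma(N)\backslash\B$. The conjugate of a
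connected Shimura variety, viewed as the tower of all its congruence
quotients, is again such a tower. We need only the following case of this
theorem.

\begin{theorem}[Kazhdan, Borovoi, Milne \cite{Kazhdan, Borovoi, Milne};
see also \cite{MilneSuh}]
\label{thm:KBM}
For each $\sigma\in\Aut(\C)$, there are isomorphisms
$X_N^\sigma\cong\Lambda_N\backslash\B$, compatible with the projections
$X_{N'}^\sigma\to X_N^\sigma$ for $N\mid N'$, such that the lattices
$\Lambda_N$ are arithmetic and $\bigcap_N\Lambda_N=\{1\}$.
\end{theorem}

Any ball quotient of simplest type has a finite cover in common with one of
the surfaces $X_N$. Hence all of its conjugates are arithmetic. The next
lemma is well known; we include the short proof.

\begin{lemma}
\label{lem:rational}
Let $X=\Gamma\backslash\B$ be an arithmetic ball quotient that carries a
geodesic curve. Then $\Gamma$ is of simplest type, say with data $(F,E,h)$,
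and the lines that cover geodesic curves are exactly the lines $e^\perp$
with $e\in E^3$ and $h(e,e)>0$. In particular, the invariants of all
crossings of geodesic curves lie in $F$.
\end{lemma}

\begin{proof}
By the classification of arithmetic lattices \cite{PR}, after passing to a
subgroup of finite index we may assume that $\Gamma$ lies in the special
unitary group of a central simple algebra $A$ of degree $3$ over a CM field
$E$, with an involution of the second kind. Suppose that $e^\perp$ covers a
geodesic curve. Choose a nontrivial element $\gamma$ in the commutator
subgroup of its stabilizer. Then $\gamma$ fixes $e$, and acts on the line
$e^\perp$ as a hyperbolic isometry, so $\ker(\gamma-1)=\C e$. Thus
$\gamma-1$ is a nonzero, noninvertible element of $A$. Since $3$ is prime,
this forces $A=M_3(E)$, which means that $\Gamma$ is of simplest type; and
$\C e=\ker(\gamma-1)$ is defined over $E$.

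Conversely, the stabilizer in $\SU(h)$ of a positive vector $e\in E^3$ is
an anisotropic semisimple $F$-group, whose integral points act cocompactly
on $e^\perp$. The last assertion follows from \eqref{eq:angle}.
\end{proof}

\section{Separability in lattices of rank one}
\label{sect:separability}

This section proves Theorem~\ref{thm:separability}. The case of ball
quotients contains the whole argument.

\subsection{Lattices in \texorpdfstring{$\PU(2,1)$}{PU(2,1)}}
\label{subsec:pu21}

\begin{proposition}
\label{prop:pu21}
Let $\Gamma$ be a torsion-free cocompact lattice of simplest type in
$\PU(2,1)$. Then $\Gamma$ has three quasiconvex closed surface subgroups
whose product is not separable.
\end{proposition}

\begin{proof}
Let $X=\Gamma\backslash\B$, with data $(F,E,h)$, so that $F\ne\Q$.

\emph{Step 1: choosing $\sigma$.}
Let $v_1,v_2\in E^3$ be orthogonal positive vectors. For $s\in F^\times$,
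the lines $v_1^\perp$ and $(v_1+sv_2)^\perp$ cover geodesic curves, and
they cross with invariant
\[
\frac{h(v_1,v_1)}{h(v_1,v_1)+s^2h(v_2,v_2)} .
\]
If all these numbers were rational, the square of every element of $F$
would be rational, and $F$ would be $\Q$. So some crossing of geodesic
curves on $X$ has an irrational invariant $c_0$. Choose
$\sigma\in\Aut(\C)$ with $\sigma(c_0)\ne c_0$.

The ball quotient $X'=X^\sigma$ is arithmetic and carries geodesic curves,
by Theorem~\ref{thm:KBM} and Lemma~\ref{lem:angles}. By
Lemma~\ref{lem:rational}, it is of simplest type, with data $(F',E',h')$
say, and $\sigma(c_0)\in F'$. Since $\sigma^{-1}$ moves $\sigma(c_0)$, its
restriction to $F'$ is a real place different from the given one. The form
$h'$ is therefore definite at that place.

\emph{Step 2: a triangle on $X'$.}
Let $e_0,e_1,e_2$ be an orthogonal basis of $E'^3$, put $h_i=h'(e_i,e_i)$,
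and order the basis so that $h_0<0<h_1,h_2$. For a small nonzero rational
number $t$, set $e_3=e_1+e_2+te_0$. Any two of $e_1,e_2,e_3$ span a
positive definite plane. Thus the three lines $e_i^\perp$ meet pairwise,
with invariants
\[
0,\qquad c=\frac{h_1}{h_1+h_2+t^2h_0},\qquad
c'=\frac{h_2}{h_1+h_2+t^2h_0} .
\]
These lines and their three crossing points project to a triangle $\T'$ of
geodesic curves on $X'$, which closes in the universal cover by
construction.

\emph{Step 3: its conjugate on $X$.}
Let $\T$ be the conjugate of $\T'$ by $\sigma^{-1}$. By
Lemma~\ref{lem:angles}, it is a triangle of geodesic curves on $X$, with
invariants $0$, $\sigma^{-1}(c)$, and $\sigma^{-1}(c')$. By Step~1, the
three numbers $\sigma^{-1}(h_i)$ have the same sign, whence
\[
\sigma^{-1}(c)+\sigma^{-1}(c')<1 .
\]
If $\T$ closed in the universal cover, its sides would lift to three lines
meeting pairwise with these invariants, contrary to Lemma~\ref{lem:gram}.
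Corollary~\ref{cor:nonseparable} now applies, and the subgroups $H_i$ are
those of the three geodesic curves.
\end{proof}

\subsection{The other lattices}
\label{subsec:other}

\begin{lemma}
\label{lem:sublattice}
Every lattice $\Gamma$ as in Theorem~\textup{\ref{thm:separability}} has a
quasiconvex subgroup isomorphic to a torsion-free cocompact lattice of
simplest type in $\PU(2,1)$.
\end{lemma}

\begin{proof}
Lattices in $\Sp(n,1)$, $n\ge2$, and in $F_{4(-20)}$ are arithmetic
\cite{Corlette, GS}. Thus, in all cases, $\Gamma$ is commensurable with the
group of integral points of an absolutely almost simple group $\mathbf G$
over a totally real field $F$, which is compact at all real places but one.
Up to isogeny, $\mathbf G$ is one of the following \cite{PR, SV}:
\begin{enumerate}[label=(\alph*), itemsep=1.5pt]
\item the special unitary group of a diagonal hermitian form, with
coefficients in $F$, over a CM extension of $F$ or over a totally definite
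quaternion algebra;
\item the automorphism group of the Albert algebra of $3\times3$ matrices
over a totally definite octonion algebra that are hermitian with respect to
three coefficients in $F$.
\end{enumerate}
In either case, select three of the coefficients, not all of the same sign
at the noncompact place, and a quadratic subfield $E$ of the coefficient
algebra. Then $E$ is a CM field, and the three coefficients define a
hermitian form $h$ on $E^3$. Up to sign, $h$ has signature $(2,1)$ at the
noncompact place, and it is definite at the others. The inclusion of $E$
gives an $F$-homomorphism $\SU(h)\to\mathbf G$ with finite kernel.

Since $\Gamma$ is cocompact, $\mathbf G$ is anisotropic, and so is
$\SU(h)$. Hence a torsion-free subgroup of finite index in $\SU(h,\OO_E)$
embeds in $\Gamma$, and acts cocompactly on a totally geodesic complex
hyperbolic plane in the symmetric space of $\Gamma$. This subgroup is
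quasiconvex.
\end{proof}

\begin{theorem}[Minasyan]
\label{thm:minasyan}
Let $G$ be a hyperbolic group.
\begin{enumerate}[label=\textup{(\roman*)}, itemsep=1.5pt]
\item \label{min-product}
If all quasiconvex subgroups of $G$ are separable, then so is every product
of finitely many quasiconvex subgroups \textup{\cite{Minasyan-sep}}.
\item \label{min-engulf}
If $G$ is residually finite, and every proper quasiconvex subgroup is
contained in a proper subgroup of finite index, then all quasiconvex
subgroups of $G$ are separable \textup{\cite{Minasyan-res}}.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:separability}}]
Let $\Lambda\le\Gamma$ be as in Lemma~\ref{lem:sublattice}, and let
$H_1,H_2,H_3\le\Lambda$ be given by Proposition~\ref{prop:pu21}. These
subgroups are quasiconvex in $\Gamma$. The inclusion $\Lambda\to\Gamma$ is
continuous for the profinite topologies, so if $H_1H_2H_3$ were closed in
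$\Gamma$, it would be closed in $\Lambda$. This proves
part~\ref{B-product}, and part~\ref{B-subgroup} follows from
Theorem~\ref{thm:minasyan}\ref{min-product}.

The group $\Gamma$ is finitely generated and linear, hence residually
finite. By part~\ref{B-subgroup} and
Theorem~\ref{thm:minasyan}\ref{min-engulf}, some proper quasiconvex
subgroup $H$ lies in no proper subgroup of finite index. Then $H$ has
infinite index, and $HN=\Gamma$ for every normal subgroup $N$ of finite
index. This is part~\ref{B-dense}.
\end{proof}

\begin{remark}
\label{rem:hirzebruch}
One of the lattices covered by Theorem~\ref{thm:separability} comes from
the theory of line arrangements. Hirzebruch's covering surface of exponent
$5$, associated with the complete quadrilateral, is a ball quotient
\cite{Hirzebruch}. Its group is commensurable with the Deligne--Mostow
lattice with five weights equal to $2/5$, which is of simplest type over
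$\Q(\sqrt5)$ \cite{DM}.
\end{remark}

\section{Bending a crossing}
\label{sect:bending}

We use the following theorem of Gromov \cite[\S4.4]{Gromov}; for proofs,
see Charney and Davis \cite{CD} and Allcock \cite{Allcock}. By a
\emph{normal crossing cover} we mean a finite branched cover of
$4$-manifolds, locally of the form $(u,v)\mapsto(u^a,v^b)$.

\begin{theorem}
\label{thm:gromov}
Let $Y$ be a closed Riemannian $4$-manifold of sectional curvature at most
$\kappa\le0$. Let $D\subset Y$ be a union of closed totally geodesic
surfaces which meet orthogonally, in double points only. Then every normal
crossing cover of $Y$ branched along $D$, with the induced length metric,
is locally $\CAT(\kappa)$.
\end{theorem}

The curves that we need are not orthogonal. We show that a crossing can be
made orthogonal if there is enough room around it. Spreading a change of
metric over a long radial interval is a standard device
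\cite{GT, FJ}; what matters here is that the change should preserve the
contact structure of the spheres. Let $g$ denote the metric of $\B$, and
$B(p,r)$ its open balls.

\begin{lemma}
\label{lem:bending}
Let $M_1,M_2$ be distinct lines through $p\in\B$. There are a number
$R_0>1$, depending only on their angle, and a Riemannian metric $g'$ on
$\B\setminus\{p\}$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}, itemsep=1.5pt]
\item \label{bend-support}
$g'=g$ outside a compact subset of $B(p,R_0)$, and also near
$(M_1\cup M_2)\setminus\{p\}$.
\item \label{bend-center}
Some homeomorphism of $B(p,1)$ fixing $p$ is an isometry from $g'$ to $g$
away from $p$, and carries $M_1$ and $M_2$ to orthogonal lines.
\item \label{bend-curvature}
The sectional curvature of $g'$ is at most $-1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_1,V_2,V_3$ be the standard invariant frame on $S^3$, with $V_3$
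generating the Hopf flow, and let $\theta_1,\theta_2,\theta_3$ be the dual
coframe. In polar coordinates about $p$, we have $g=dr^2+g_r$, where
\[
g_r=\sinh^2r\,(\theta_1^2+\theta_2^2)+\sinh^2r\cosh^2r\;\theta_3^2 .
\]
The metrics $g_r$ and the contact form $\theta_3$ are invariant under
$\U(2)$, and $M_i$ is the cone on a Hopf circle $S_i$.

\emph{Step 1: the metric.}
Choose a smooth path $u_t\in\U(2)$, for $0\le t\le1$, such that $u_0=1$,
the circle $u_t(S_2)$ is always disjoint from $S_1$, and $u_1(S_2)$ is
orthogonal to $S_1$. This is a contact isotopy. Multiply its contact
Hamiltonian by a function that vanishes near $S_1$ and equals $1$ near
$\bigcup_t u_t(S_2)$. The result generates a contact isotopy $\varphi_t$ of
$S^3$, which is the identity near $S_1$ and agrees with $u_t$ near $S_2$.

Given $\delta\in(0,1)$, choose $R_0$ and a smooth function $t(r)\in[0,1]$,
equal to $1$ for $r\le1$ and to $0$ for $r\ge R_0-1$, with
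$|t'|,|t''|\le\delta$. Set
\[
g'=dr^2+\varphi_{t(r)}^*\,g_r .
\]
Property~\ref{bend-support} holds because $\varphi_t$ is unitary near $S_1$
and near $S_2$. Property~\ref{bend-center} holds with the homeomorphism
$(r,x)\mapsto(r,\varphi_1(x))$. It remains to bound the curvature along a
sphere $r=r_0\ge1$, uniformly in $r_0$.

\emph{Step 2: the curvature.}
Consider the $g$-orthonormal frame
\[
W_0=\partial_r,\qquad W_1=\frac{V_1}{\sinh r},\qquad
W_2=\frac{V_2}{\sinh r},\qquad W_3=\frac{V_3}{\sinh r\cosh r} .
\]
Up to constant factors, its nonzero structure functions are $\coth r$,
$\coth 2r$, and $1/\sinh 2r$. These functions and their derivatives are
bounded for $r\ge1$.

After the change of coordinates $\id\times\varphi_{t(r_0)}$, the metric
$g'$ becomes $dr^2+\psi_r^*g_r$, where
$\psi_r=\varphi_{t(r)}\circ\varphi_{t(r_0)}^{-1}$. Write
$d\psi_r(V_a)=\sum_bA_{ba}V_b$. Along $r=r_0$, the matrix $A$ is the
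identity, and its derivatives of orders one and two with respect to
$\partial_r$ and the $V_a$ are $O(\delta)$. The implied constant depends
only on the isotopy $\varphi_t$.

Since $\psi_r$ is a contactomorphism, $A_{31}=A_{32}=0$. These are the only
two entries that the passage to the frame $W_1,W_2,W_3$ would enlarge. The
matrix $\tilde A$ of $d\psi_r$ in that frame therefore differs from $A$
only in that $A_{13}$ and $A_{23}$ are divided by $\cosh r$. The Gram
matrix of $g'$ in the frame $W_0,\dots,W_3$ is
$1\oplus\tilde A^{\mathsf T}\tilde A$. Along $r=r_0$, it is the identity,
and its first two derivatives with respect to the $W_a$ are $O(\delta)$,
uniformly in $r_0\ge1$.

By the Koszul formula, the curvature tensor is a universal expression in
the Gram matrix and its inverse, its first two derivatives, and the
structure functions with their first derivatives. Hence the sectional
curvatures of $g'$ differ from those of $g$ by $O(\delta)$. For $\delta$
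small enough, this gives \ref{bend-curvature}.
\end{proof}

\begin{proposition}
\label{prop:cat}
Let $Y=\Lambda\backslash\B$ be a ball quotient, and let $D\subset Y$ be a
union of smooth geodesic curves, with double points only. Let $R_0$ be
valid in Lemma~\textup{\ref{lem:bending}} for all the angles of $D$.
Suppose that every ball of radius $2R_0$ in $\B$ meets at most two of the
lines above $D$. Then every normal crossing cover of $Y$ branched along $D$
carries a locally $\CAT(-1)$ metric.
\end{proposition}

\begin{proof}
If $p$ is a crossing point of two lines above $D$, then $B(p,2R_0)$ meets
no third line, and so contains no other crossing point. The balls
$B(p,R_0)$ are therefore pairwise disjoint. As $\Lambda$ permutes their
centers freely, they project to disjoint embedded balls in $Y$, one for
each double point of $D$.

On each of these balls, replace the metric by that of
Lemma~\ref{lem:bending}, and use the homeomorphism of
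part~\ref{bend-center} as a chart at the center. We obtain a Riemannian
manifold homeomorphic to $Y$, of curvature at most $-1/2$, in which the
components of $D$ are totally geodesic and meet orthogonally. Apply
Theorem~\ref{thm:gromov}, and rescale.
\end{proof}

\section{Branched covers: what conjugation changes}
\label{sect:covers}

\subsection{A configuration with a triangle}
\label{subsec:configuration}

Let $\zeta=e^{2\pi i/7}$, $E=\Q(\zeta)$, and
$\eta=2\cos(\pi/7)=-\zeta^3-\zeta^4$. Let $h$ be the hermitian form on
$E^3$ whose matrix in the standard basis $e_1,e_2,e_3$ is
\begin{equation}
\label{eq:gram}
\begin{pmatrix}
2&0&-\eta\\
0&2&-1\\
-\eta&-1&2
\end{pmatrix} .
\end{equation}
Its determinant is $2(3-\eta^2)$. The number $\eta^2=2+\zeta+\zeta^{-1}$ is
approximately $3.25$, and its other two conjugates are approximately $1.55$
and $0.20$. So $h$ has signature $(2,1)$ at the given place, and is
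positive definite at the others. We use the notation $\Gamma(N)$ and $X_N$
of \S\ref{subsec:arithmetic}, and from now on $N$ is a multiple of $5$.

The lines $e_i^\perp$ meet pairwise, with invariants
\begin{equation}
\label{eq:invariants}
c_{12}=0,\qquad c_{23}=\tfrac14,\qquad c_{13}=\tfrac14\eta^2=\cos^2(\pi/7).
\end{equation}
They are defined by real equations. In the real points of $\B$, which form
the Klein model of the real hyperbolic plane, they bound a compact triangle
$\Delta$ with angles $\pi/2$, $\pi/3$, and $\pi/7$.

A vector $e\in\OO_E^3$ with $h(e,e)=2$ defines a reflection
$r_e(v)=v-h(v,e)e$ in $\U(h,\OO_E)$. Write $r_i=r_{e_i}$. The products
$r_1r_2$, $r_2r_3$, and $r_1r_3$ have orders $2$, $3$, and $7$. The group
$\U(h,\OO_E)$ normalizes $\Gamma(N)$, and we let $K_N$ be the finite group
of automorphisms of $X_N$ that it induces. Define
\[
\MM_i=\bigl\{e^\perp : e\in\OO_E^3,\ h(e,e)=2,\ e\equiv e_i \bmod N\bigr\},
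\qquad i=1,2,3 .
\]
Only finitely many integral vectors of norm $2$ define lines that meet a
given compact subset of $\B$, since such vectors are bounded at every
archimedean place. Thus $\MM_i$ is a locally finite, $\Gamma(N)$-invariant
family of lines. Its image $C_i\subset X_N$ is a finite union of geodesic
curves.

\begin{lemma}
\label{lem:configuration}
\begin{enumerate}[label=\textup{(\roman*)}, itemsep=1.5pt]
\item \label{conf-nc}
Each $C_i$ is smooth. For $i\ne j$, the curves $C_i$ and $C_j$ cross
transversely, always with invariant $c_{ij}$, and
$C_1\cap C_2\cap C_3=\emptyset$.
\item \label{conf-fixed}The image of $r_i$ in $K_N$ fixes $C_i$ pointwise.
\item \label{conf-triangle}
For large $N$, the only lines of $\MM_1\cup\MM_2\cup\MM_3$ that meet
$\Delta$ are $e_1^\perp$, $e_2^\perp$, and $e_3^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e\equiv e_i$ and $e'\equiv e_j$ be vectors of norm $2$ whose lines
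meet. Then $|h(e,e')|\le2$ at every archimedean place: at the given place
because $e$ and $e'$ lie in a positive definite plane, and at the others
because $h$ is definite. The algebraic integer $h(e,e')-h(e_i,e_j)$ is
divisible by $N\ge5$, and all its conjugates have modulus at most $4$.
Hence it is zero. If $i=j$, this forces $e=e'$; if $i\ne j$, the lines
cross with invariant $c_{ij}$. Three lines through one point would be
defined by three coplanar vectors with the nonsingular Gram matrix
\eqref{eq:gram}, which is impossible. This proves \ref{conf-nc}.

If $e\equiv e_i$, then $r_ir_e\in\Gamma(N)$, and $r_e$ fixes $e^\perp$;
this gives \ref{conf-fixed}. For \ref{conf-triangle}, take $N$ so large
that, among the finitely many vectors of norm $2$ whose lines meet
$\Delta$, only $e_i$ is congruent to $e_i$.
\end{proof}

\subsection{The conjugate configuration}
\label{subsec:sparse}

Fix $\sigma\in\Aut(\C)$ with $\sigma(\zeta)=\zeta^2$, and write
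$X_N^\sigma=\Lambda_N\backslash\B$ as in Theorem~\ref{thm:KBM}. Let
$\MM_i'$ be the family of lines in $\B$ above $C_i^\sigma$. By
Lemmas~\ref{lem:angles} and~\ref{lem:configuration}, two lines of $\MM_i'$
and $\MM_j'$ that meet, with $i\ne j$, have invariant $\sigma(c_{ij})$.
These three numbers are $0$, $1/4$, and $\cos^2(2\pi/7)$, and
\begin{equation}
\label{eq:no-triangle}
\tfrac14+\cos^2(2\pi/7)<1 .
\end{equation}

\begin{lemma}
\label{lem:sparse}
Let $R>0$. For all sufficiently divisible $N$, every ball of radius $R$ in
$\B$ meets at most two lines of $\MM_1'\cup\MM_2'\cup\MM_3'$.
\end{lemma}

\begin{proof}
The group $K_N$ acts on $X_N^\sigma$ by conjugation of its action on $X_N$.
Let $\Lambda\le\PU(2,1)$ be the group of all lifts to $\B$ of elements of
$K_N$. It does not depend on $N$, because $K_N\to K_5$ is onto, with kernel
the deck group of $X_N^\sigma\to X_5^\sigma$. Thus $\Lambda$ is a cocompact
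lattice, in which each $\Lambda_N$ is normal, with $\Lambda/\Lambda_N=K_N$.

Let $M\in\MM_i'$. By Lemma~\ref{lem:configuration}\ref{conf-fixed}, some
lift $s_M\in\Lambda$ of $r_i$ fixes $M$ pointwise. Its square lies in
$\Lambda_N$ and has a fixed point, so $s_M$ is an involution, with fixed
set $M$.

Since $\Lambda$ is discrete and cocompact, there are only finitely many
conjugacy classes of pairs $(s,s')$ of involutions in $\Lambda$ whose fixed
sets both meet some ball of radius $R$. The subgroups $\Lambda_N$ are
normal and have trivial intersection. So, for $N$ sufficiently divisible,
$\Lambda_N$ contains no nontrivial element of the form $ss'$ or
$(ss')^{42}$, with $(s,s')$ such a pair.

Now let $M\in\MM_i'$ and $M'\in\MM_j'$ be distinct lines meeting a common
ball of radius $R$. If $i=j$, then $s_Ms_{M'}$ is a nontrivial element of
$\Lambda_N$, which we have excluded. So $i\ne j$. The order of $r_ir_j$
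divides $42$, hence $(s_Ms_{M'})^{42}$ lies in $\Lambda_N$, and is
therefore trivial. The group generated by $s_M$ and $s_{M'}$ is then
finite, so it fixes a point of $\B$, and this point lies on $M\cap M'$.

It follows that three lines meeting a common ball of radius $R$ would
belong to three different families and would meet pairwise. By
\eqref{eq:no-triangle}, this contradicts Lemma~\ref{lem:gram}.
\end{proof}

\subsection{The surface}
\label{subsec:surface}

To construct branched covers, we need the following result.

\begin{theorem}[Stover and Toledo \cite{ST}]
\label{thm:ST}
Let $Y$ be the quotient of $\B$ by a torsion-free cocompact congruence
lattice of simplest type, and let $D\subset Y$ be a smooth totally geodesic
divisor. For every $d\ge1$, the class of $D$ becomes divisible by $d$ in
the integral cohomology of some finite \'etale cover of $Y$.
\end{theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:aspherical}}]
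\emph{Step 1: the construction.}
Let $R_0$ be valid in Lemma~\ref{lem:bending} for the angles $\pi/2$,
$\pi/3$, and $2\pi/7$. Choose $N$ so that
Lemma~\ref{lem:configuration}\ref{conf-triangle} holds, and so that
Lemma~\ref{lem:sparse} holds with $R=2R_0$. By Theorem~\ref{thm:ST}, there
is a connected finite \'etale cover $Y\to X_N$ on which the preimage $D_i$
of each $C_i$ has a class divisible by $2$. Since $\operatorname{Pic}^0(Y)$
is divisible, the line bundles $\OO_Y(D_i)$ have square roots. Put
$D=D_1\cup D_2\cup D_3$.

Let $Z\to Y$ be the fiber product of three double covers, branched along
$D_1$, $D_2$, and $D_3$, respectively. It is a Galois cover with group
$A=(\Z/2)^3$, and the inertia group along $D_i$ is the $i$-th factor. The
surface $Z$ is smooth, by Lemma~\ref{lem:configuration}\ref{conf-nc}, and
it is connected, since the inertia groups generate $A$. As $D$ has no
triple points, the element $\iota=(1,1,1)$ lies in no stabilizer. Hence
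\[
S=Z/\langle\iota\rangle
\]
is a smooth projective surface, and $S\to Y$ is a normal crossing cover
branched along $D$. We take $X=S^\sigma$ and $\tau=\sigma^{-1}$, so that
$X^\tau=S$.

\emph{Step 2: $X$ is negatively curved.}
The morphism $X\to Y^\sigma$ is a normal crossing cover, branched along
$D^\sigma$. The ball quotient $Y^\sigma$ is a finite cover of $X_N^\sigma$,
and the lines above $D^\sigma$ are those of $\MM_1'\cup\MM_2'\cup\MM_3'$.
By the choice of $N$, Proposition~\ref{prop:cat} applies, and $X$ carries a
locally $\CAT(-1)$ metric. Its universal cover is then $\CAT(-1)$, hence
contractible and hyperbolic \cite{BH}. This proves part~\ref{A-cat}.

\emph{Step 3: $\pi_1(S)$ has torsion.}
Let $G$ be the quotient of $\pi_1(Y\setminus D)$ by the squares of all
meridians of $D$. The cover $Z$ corresponds to an epimorphism
$\lambda\colon G\to A$, and $\pi_1(S)=\lambda^{-1}(\langle\iota\rangle)$.

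Choose a basepoint in the interior of the real triangle $\Delta$. Let
$\mu_i$ be the loop that runs inside $\Delta$ towards the side contained in
$e_i^\perp$, circles that line once, and returns the same way. By
Lemma~\ref{lem:configuration}\ref{conf-triangle}, no other line of the
configuration meets $\Delta$. For $i\ne j$, we may therefore slide $\mu_i$
and $\mu_j$ along their sides until they share a tail, inside $\Delta$,
that ends near the common vertex. Near this vertex the complement of the
configuration is a product of two punctured discs, so $\mu_i$ and $\mu_j$
commute. (This is the computation of the group of three generic lines in
$\C^2$; compare \cite{Hattori}.)

Projecting to $Y$, we obtain three pairwise commuting elements
$\mu_1,\mu_2,\mu_3\in G$, with $\mu_i^2=1$, which $\lambda$ maps to the
standard basis of $A$. Their product $\mu$ satisfies $\mu^2=1$ and
$\lambda(\mu)=\iota$. So $\mu$ is an involution in $\pi_1(S)$, and
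$\lambda$ retracts $\pi_1(S)$ onto $\langle\mu\rangle$. The fundamental
group of an aspherical manifold is torsion-free, so $S$ is not aspherical.
This proves part~\ref{A-torsion}.

\emph{Step 4: the completion.}
The groups $\pi_1(X)$ and $\pi_1(S)$ have isomorphic profinite completions,
so the completion of $\pi_1(X)$ retracts onto a subgroup of order $2$. Its
continuous cohomology with coefficients in $\F_2$ is thus nonzero in every
degree, whereas $H^q(\pi_1(X);\F_2)=H^q(X;\F_2)=0$ for $q>4$. Hence
$\pi_1(X)$ is not good.
\end{proof}

\subsection{What the argument leaves open}
\label{subsec:questions}

The proof of Theorem~\ref{thm:aspherical} does not tell us whether
$\pi_1(X)$ is residually finite. Nor does the failure of goodness for
$\pi_1(X)$ decide whether the lattices $\Gamma(N)$ are good.

\begin{question}
\label{quest:rf}
Is there an aspherical smooth projective variety with residually finite
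fundamental group, one of whose conjugates is not aspherical?
\end{question}

The proof of Theorem~\ref{thm:separability} needs both geodesic curves and
a second real place. In $\PU(2,1)$, the arithmetic lattices defined by
division algebras have no geodesic curves, and the non-cocompact arithmetic
lattices are defined over $F=\Q$.

\begin{question}
\label{quest:other}
Does every lattice in $\PU(n,1)$, with $n\ge2$, have a geometrically finite
subgroup that is not separable?
\end{question}

\end{document}
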